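# The isoperimetric problem in Sol₃

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the isoperimetric problem in the Thurston geometry $\mathrm{Sol}_3$. For every volume there is exactly one isoperimetric region up to left translation, and the isoperimetric regions are exactly the balls bounded by the constant mean curvature spheres. All these spheres are therefore weakly stable. The isoperimetric profile is real analytic and strictly concave. This proves the remaining part of a 2008 conjecture of Daniel and Mira.

## 1. Introduction

The space $\mathrm{Sol}_3$ is $\mathbb R^3$ with the left-invariant metric
$$e^{2z}dx^2+e^{-2z}dy^2+dz^2 .$$
It is the only Thurston geometry with no one-parameter group of rotations, and no explicit description of its constant mean curvature (CMC) spheres is known.

Daniel and Mira [DM] proved that for each $H>1/\sqrt3$ there is a unique sphere $S_H$ of constant mean curvature $H$, up to left translation, and that it is embedded and has index one. They conjectured [DM, §6] that the same holds for all $H>0$, and that **every $S_H$ solves the isoperimetric problem**.

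Meeks [Me] proved the first half of the conjecture. Meeks, Mira, Pérez and Ros [MMPR2] later classified CMC spheres in all homogeneous three-manifolds. The second half is the $\mathrm{Sol}_3$ case of the Isoperimetric Domains Conjecture; see [MMPR1, §1] and [MPT, Conjecture 15.18].

The following was known about the second half.

* Every isoperimetric region is bounded by some $S_H$ [DM].
* $S_H$ is isoperimetric for large $H$; see [MMPR2, §3].
* $S_H$ is isoperimetric for some sequence $H\to0$. This was deduced in [DM] from estimates of Pittet [Pi].

It remained possible that some $S_H$ are unstable, or that different spheres enclose the same volume. Index one does not exclude this: there are unstable index-one CMC spheres in $\mathbb S^2\times\mathbb R$ [So] and in some Berger spheres [TU].

Among the other Thurston geometries, the isoperimetric problem has been solved in the space forms, in $\mathbb H^2\times\mathbb R$ [HH], in $\mathbb S^2\times \mathbb R$ [Pe], and recently in $\mathrm{Nil}_3$ by Espinar and Mira [EM]. In all these spaces the CMC spheres are explicit surfaces of revolution.

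Let $\Omega_H$ be the ball bounded by $S_H$. Let $V(H)$ be its volume and $A(H)$ the area of $S_H$.

**Theorem A.** *In $\mathrm{Sol}_3$ the following hold.*

1. *$H\mapsto V(H)$ is a decreasing real analytic diffeomorphism of $(0,\infty)$.*
2. *Every set of volume $V(H)$ has perimeter at least $A(H)$. Equality holds only for left translates of $\Omega_H$, up to null sets.*
3. *Every CMC sphere is weakly stable. Its second variation on functions of mean zero vanishes only on normal components of Killing fields.*
4. *The isoperimetric profile $I$ is real analytic on $(0,\infty)$, and $I''<0$.*

Theorem A follows from a differential inequality.

**Theorem B.** *For every $H>0$,*
$$-HA'(H)=-2H^2V'(H)\ \ge\ \Big(2-\frac{\pi^2}{64}\Big)A(H).$$

For comparison, round spheres in Euclidean space satisfy $-HA'=2A$.

**Method.** As in the standard stability criterion [Ko], we must show that $\int u>0$, where $Lu=2H$ and $L$ is the Jacobi operator. Neither the surface nor $u$ is explicit.

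We slice $S_H$ by the level curves of
$$t=2Hz-\langle N,\partial_z\rangle .$$
This function is one coordinate of an auxiliary convex surface, built from the three Jacobi fields by Lelieuvre's classical formula from affine geometry (§3). Wirtinger's inequality bounds $\int u$ from below by an integral of signed areas of plane curves attached to the slices (§6). That step is modelled on slicing proofs of the Brunn–Minkowski inequality, such as Knothe's [Kn]. The signed areas are estimated in §5, using a monotonicity property of the spheres proved by the maximum principle in §4.

## 2. Notation and known results

The fields $E_1=e^{-z}\partial_x$, $E_2=e^z\partial_y$, $E_3=\partial_z$ form a positive left-invariant orthonormal frame. They are divergence free. For $v=\sum v_iE_i$,
$$\bar\nabla_vE_1=-v_1E_3,\qquad \bar\nabla_vE_2=v_2E_3,\qquad \bar\nabla_vE_3=v_1E_1-v_2E_2. \tag{2.1}$$
The Killing fields
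$$F_1=\partial_x,\qquad F_2=\partial_y,\qquad F_3=-x\partial_x+y\partial_y+\partial_z$$
commute with the $E_i$. Their dual coframe is
$$\alpha_1=dx+x\,dz,\qquad \alpha_2=dy-y\,dz,\qquad \alpha_3=dz,$$
and $\alpha_1\wedge\alpha_2\wedge\alpha_3$ is the volume form. We use the isometries
$$R_1(x,y,z)=(-x,y,z),\quad R_2(x,y,z)=(x,-y,z),\quad R_3(x,y,z)=(y,x,-z).$$

On a closed embedded surface, let $N=\sum N_iE_i$ be the **outward** unit normal. Put $\nu=N_3$, and let $G=(N_1,N_2,N_3)$ be the Gauss map into $\mathbb S^2$. The shape operator is $\mathcal Sv=\bar\nabla_vN$, with $\operatorname{tr}\mathcal S=2H$. We orient the surface by $Jv=N\times v$ and write $dA$ for its area form.

The Jacobi operator is $L=\Delta+|\mathcal S|^2+\operatorname{Ric}(N,N)$. Its index form is $Q(v,w)=-\int vLw\,dA$. Weak stability means that $Q(v,v)\ge0$ whenever $\int v\,dA=0$. The functions $f_i=\langle F_i,N\rangle$ satisfy $Lf_i=0$ on a CMC surface, and
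$$f_1=e^zN_1,\qquad f_2=e^{-z}N_2 .$$

We use the following published results.

**(K1)** ([DM], [Me]; see also [MMPR2, Theorems 1.1 and 1.2].) For each $H>0$ there is an embedded sphere $S_H$ of constant mean curvature $H$, invariant under all isometries fixing the origin. These spheres form a real analytic family. Every immersed CMC sphere, and every closed connected embedded CMC surface, is a left translate of some $S_H$.

**(K2)** (Same references.) $S_H$ has index one, and $\ker L=\operatorname{span}(f_1,f_2,f_3)$. Its Gauss map is an orientation-preserving diffeomorphism.

**(K3)** ([DM, §5.3].) On $S_H$ one has $|\mathcal S|^2<4H^2+4H+2$. For $H>1/\sqrt3$, the intrinsic diameter of $S_H$ is at most $8\pi/\sqrt{3(3H^2-1)}$.

**(K4)** (Standard existence and regularity; see [MMPR1, §2.1 and Theorem 1.4].) Isoperimetric regions exist for every volume. Each is, up to a null set, a smooth compact domain with connected CMC boundary.

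## 3. Coordinates built from the Jacobi fields

Fix $H>0$ and put $\Sigma=S_H$. Define an endomorphism $B$ of $T\Sigma$ by
$$Bv=\sum_i dN_i(v)E_i .$$
It need not be symmetric. By (K2), $\kappa:=\det B>0$.

**Lemma 3.1.** *There is a tangent vector field $\xi$ such that*
$$\operatorname{tr}B=2H,\qquad \nabla f_i=BF_i^\top-f_i\xi,\qquad \Delta z=N_2^2-N_1^2-2H\nu. \tag{3.1}$$

*Proof.* Fix $p\in\Sigma$ and let $\bar N=\sum N_i(p)E_i$. At $p$ we have $\mathcal Sv=Bv+\bar\nabla_v\bar N$. The field $\bar N$ has unit length and zero divergence, so the last term has zero trace on $T_p\Sigma$. This gives the first formula.

Since $F_i$ is Killing and commutes with $\bar N$,
$$df_i(v)=\langle \mathcal SF_i^\top,v\rangle-\langle\bar\nabla_NF_i,v\rangle
=\langle BF_i^\top+\bar\nabla_{F_i^\top}\bar N-\bar\nabla_{F_i}\bar N,\,v\rangle .$$
This is the second formula, with $\xi(p)=\bar\nabla_N\bar N$. The third follows from $\nabla z=E_3-\nu N$ and (2.1). ∎

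Put $C=2H\,\mathrm{Id}-B$. Then $\operatorname{tr}C=2H$ and $\det C=\kappa$. Throughout, $(i,j,k)$ denotes a cyclic permutation of $(1,2,3)$.

**Lemma 3.2.** *There are smooth functions $Y_1,Y_2,Y_3$ on $\Sigma$ with $dY_k=\alpha_k\circ C$. They satisfy*
$$\nabla Y_k=J(f_i\nabla f_j-f_j\nabla f_i),\qquad \sum_l f_l\,dY_l=0, \tag{3.2}$$
$$dY_i\wedge dY_j=\kappa f_k\,dA,\qquad \alpha_i\wedge dY_j+dY_i\wedge\alpha_j=2Hf_k\,dA. \tag{3.3}$$

*Proof.* The vector $F_i\times F_j$ is metrically dual to $\alpha_k$, and $f_iF_j-f_jF_i=-J(F_i\times F_j)^\top$. By (3.1) and the $2\times2$ matrix identity $-JBJ=C^*$,
$$J(f_i\nabla f_j-f_j\nabla f_i)=C^*(F_i\times F_j)^\top .$$
The right side is dual to $\alpha_k\circ C$. Since $Lf_i=Lf_j=0$, the field $f_i\nabla f_j-f_j\nabla f_i$ is divergence free. So $\alpha_k\circ C$ is closed, and hence exact on the sphere. This proves the first formula in (3.2), which implies the second.

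Finally, $\alpha_i\wedge\alpha_j=f_k\,dA$ on $\Sigma$. Together with $\det C=\kappa$ and $\operatorname{tr}C=2H$, this gives (3.3). ∎

Let $p_\pm=G^{-1}(0,0,\pm1)$ be the *poles*, and let $\Sigma^\circ=\Sigma\setminus\{p_+,p_-\}$. The poles are fixed by $R_1$ and $R_2$, and are exchanged by $R_3$. We choose the additive constants so that $Y_1(p_+)=Y_2(p_+)=0$ and
$$Y_3=t:=2Hz-\nu .$$
Then
$$\begin{aligned}
dY_1&=dx\circ C+x\,dt=2H\,dx-e^{-z}dN_1+x\,dt,\\
dY_2&=dy\circ C-y\,dt=2H\,dy-e^{z}dN_2-y\,dt .
\end{aligned} \tag{3.4}$$
It follows that $dx\wedge dY_2+dY_1\wedge dy=2H\,dx\wedge dy-d(xy)\wedge dt$. Hence
$$x\,dY_2+Y_1\,dy-2Hx\,dy+xy\,dt\quad\text{is exact on }\Sigma. \tag{3.5}$$

On $\Sigma^\circ$ write $(f_1,f_2)=\rho(\cos\theta,\sin\theta)$ with $\rho>0$. We use the plane vectors
$$X=(x,y),\qquad Y=(Y_1,Y_2),\qquad \mathbf e=(\cos\theta,\sin\theta),\qquad \mathbf e'=(-\sin\theta,\cos\theta).$$
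Subscripts $\theta$ and $t$ denote partial derivatives in the following coordinates.

**Lemma 3.3.** *The map $(\theta,t)$ is an orientation-preserving diffeomorphism from $\Sigma^\circ$ onto a cylinder $(\mathbb R/2\pi\mathbb Z)\times(t_-,t_+)$. The induced metric and area form are*
$$\Lambda\,(\rho^2d\theta^2+\rho^{-2}dt^2),\qquad dA=\Lambda\,d\theta\wedge dt, \tag{3.6}$$
*where $\Lambda$ is positive and bounded. With $r=\kappa\rho\Lambda>0$,*
$$Y_\theta=r\,\mathbf e',\qquad \mathbf e\cdot Y_t=-f_3/\rho,\qquad \mathbf e\cdot Y_{tt}=-r/\rho^4 . \tag{3.7}$$

*Proof.* Since $dt=dz\circ C$, the only critical points of $t$ are the two poles. They must be its minimum and maximum, and all other level sets are circles.

By (3.2), $\nabla t=\rho^2J\nabla\theta$. So $(\theta,t)$ is an orientation-preserving local diffeomorphism, and $\theta$ restricts to a covering map on each level circle. The set $\{\theta=0\}$ is the preimage of a meridian under $G$. It is therefore a connected arc, and $t$ is strictly monotone along it. Hence each covering has one sheet.

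The same gradient identity gives (3.6), with $\Lambda=\rho^2/|\nabla t|^2$. Both $\rho$ and $|\nabla t|$ are comparable to $|\nabla z|=\sqrt{1-\nu^2}$, so $\Lambda$ is bounded.

The first formula in (3.7) is the first identity in (3.3) for $k=1,2$. The second follows from $\sum f_l\,dY_l=0$. For the third, (3.2) gives
$$\cos\theta\,\nabla Y_2-\sin\theta\,\nabla Y_1=-\rho^2J\nabla(f_3/\rho).$$
Pairing with $\partial_\theta$ and using $J\partial_\theta=\rho^2\partial_t$ yields $r=\rho^4(f_3/\rho)_t$. ∎

The symbol $\oint$ denotes integration over a level circle of $t$, in the direction of increasing $\theta$. If $\omega$ is a smooth one-form on $\Sigma$ with $d\omega=h\,dA$, Stokes' theorem gives
$$\frac d{dt}\oint\omega=-\oint h\Lambda\,d\theta,\qquad \oint\omega\to0\quad\text{as }t\to t_\pm. \tag{3.8}$$

The reflections $R_1$ and $R_2$ preserve $t$ and act by $\theta\mapsto\pi-\theta$ and $\theta\mapsto-\theta$. Call a map $U=(U_1,U_2):\Sigma^\circ\to\mathbb R^2$ *symmetric* if
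$$U\circ R_1=(-U_1,U_2),\qquad U\circ R_2=(U_1,-U_2).$$
Then $U_1=0$ at $\theta=\pi/2$, and $U_2=0$ at $\theta=0$. The map $X$ is symmetric. So is $Y$, by (3.4) and our choice of constants.

## 4. Monotonicity of the height along the slices

**Proposition 4.1.** *For every $H>0$, one has $z_\theta\le0$ when $0\le\theta\le\pi/2$.*

*Proof.* Identify each $S_H$ with $\mathbb S^2$ by its Gauss map. The function $(dz\wedge d\nu)/dA$ is smooth on $(0,\infty)\times\mathbb S^2$. It is odd in $N_1$ and in $N_2$, because the reflections preserve $z$ and $\nu$ and reverse $dA$. Hence
$$dz\wedge d\nu=\gamma\,N_1N_2\,dA$$
for a smooth function $\gamma$ on $(0,\infty)\times\mathbb S^2$. It is invariant under $R_1,R_2,R_3$. Since $dz\wedge d\nu=-dz\wedge dt$,
$$z_\theta=-\gamma\Lambda\rho^2\sin\theta\cos\theta . \tag{4.1}$$

The set of $H$ for which $\gamma>0$ on all of $S_H$ is open. We show that it is nonempty (Step 1) and closed (Steps 2 and 3). This proves the proposition.

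**Step 1: $\gamma>0$ for some large $H$.** By (2.1),
$$d\nu(v)=\langle\mathcal Sv,E_3\rangle+N_1v_1-N_2v_2 .$$
If $\mathcal S^\circ$ is the trace-free part of $\mathcal S$, it follows that
$$(\gamma-2)N_1N_2=\langle\mathcal S^\circ\nabla z,J\nabla z\rangle. \tag{4.2}$$

Multiply the ambient metric by $H^2$, take $p_+$ as base point, and let $H\to\infty$. The ambient metrics converge smoothly to the Euclidean metric, and their curvature tensors are $O(H^{-2})$ together with all covariant derivatives. The frames $E_i/H$ converge to a parallel frame.

By (K3), the rescaled spheres have bounded second fundamental form and bounded intrinsic diameter. They have mean curvature $1$, so a sequence of them converges smoothly to an immersed CMC sphere in Euclidean space. This sphere is round by Hopf's theorem. In particular, the Gauss maps converge smoothly to a diffeomorphism.

Let $\hat{\mathcal S}^\circ=\mathcal S^\circ/H$ be the rescaled trace-free shape operator. By the Codazzi equation, $\operatorname{div}\hat{\mathcal S}^\circ=O(H^{-2})$ in every $C^m$ norm. The divergence is an elliptic operator on trace-free symmetric two-tensors on a surface. Its kernel consists of the real parts of holomorphic quadratic differentials, so it is trivial on a sphere. Since the induced metrics converge smoothly, the elliptic estimates are uniform along the sequence. They give $\hat{\mathcal S}^\circ=O(H^{-2})$ in every $C^m$ norm.

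The right side of (4.2) is therefore $O(H^{-1})$ in $C^2(\mathbb S^2)$. It is odd in $N_1$ and in $N_2$, so its quotient by $N_1N_2$ is uniformly $O(H^{-1})$. Thus $\gamma\to2$ uniformly along the sequence.

**Step 2: if $\gamma\ge0$ on $\Sigma$, then $\gamma>0$ on $\Sigma^\circ$.** Define
$$a(\theta,z)=\big(e^{-2z}\cos^2\theta+e^{2z}\sin^2\theta\big)^{1/2},\qquad \ell(\theta,z)=\partial_z\log a .$$
Then $\rho^2=(1-\nu^2)/a^2$ and $N_2^2-N_1^2=(1-\nu^2)\ell$. For $0<\theta<\pi/2$ we have $\ell=\tanh(2z+\log\tan\theta)$. So the derivative $\partial_\theta\ell$, taken at fixed $z$, is positive there.

By (3.6), the identity $|\nabla z|^2=1-\nu^2$ reads
$$\Lambda(1-\nu^2)=\rho^{-2}z_\theta^2+\rho^2z_t^2. \tag{4.3}$$
The formula for $\Delta z$ in (3.1) thus becomes
$$(\rho^{-2}z_\theta)_\theta+(\rho^2z_t)_t=(\rho^{-2}z_\theta^2+\rho^2z_t^2)\Big(\ell-\frac{2H\nu}{1-\nu^2}\Big).$$
Since $\nu=2Hz-t$,
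$$(\log\rho^2)_t=-\frac{2\nu(2Hz_t-1)}{1-\nu^2}-2\ell z_t .$$
Dividing the equation by $\rho^2$, we obtain
$$z_{tt}+\rho^{-4}z_{\theta\theta}+\beta z_\theta+\frac{2\nu\,z_t(1-Hz_t)}{1-\nu^2}=3\ell\,z_t^2$$
for a smooth function $\beta$ on $\Sigma^\circ$.

Differentiate in $\theta$, put $\psi=z_\theta$, and use $\nu_\theta=2H\psi$. The result has the form
$$\psi_{tt}+\rho^{-4}\psi_{\theta\theta}+\beta_1\psi_\theta+\beta_2\psi_t+\beta_0\psi=3(\partial_\theta\ell)\,z_t^2, \tag{4.4}$$
with coefficients smooth on $\Sigma^\circ$.

On the strip $0<\theta<\pi/2$, the right side of (4.4) is nonnegative and $\psi\le0$. On the two edges of the strip, $\psi=0$. If $\psi$ vanished identically on the strip, (4.4) would give $z_t=0$ too, contradicting $dz\ne0$.

The strong maximum principle and Hopf's boundary lemma need no sign condition on $\beta_0$ when the maximum value is zero. They give $\psi<0$ in the strip and $\psi_\theta\neq0$ on its edges. By (4.1) and symmetry, $\gamma>0$ on $\Sigma^\circ$.

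**Step 3: if $\gamma\ge0$ on $\Sigma$, then $\gamma(p_\pm)>0$.** By the symmetry $R_3$, it suffices to treat $p_+$. Move it to the origin by a left translation along the $z$-axis. Near the origin, $\Sigma$ is a graph $z=w(x,y)$, with $w$ even in $x$ and in $y$. We have
$$G=\nu\,(-e^{-w}w_x,\,-e^ww_y,\,1),\qquad \nu=(1+\Gamma)^{-1/2},\qquad \Gamma=e^{-2w}w_x^2+e^{2w}w_y^2 .$$
The equation $\operatorname{tr}B=2H$ reads
$$-e^{-w}(e^{-w}\nu w_x)_x-e^w(e^w\nu w_y)_y=2H. \tag{4.5}$$
Write
$$w=-\tfrac12(k_1x^2+k_2y^2)+w_4+O_6,\qquad w_4=c_1x^4+c_2x^2y^2+c_3y^4,$$
where $O_6$ denotes terms of order at least six. Then $k_1+k_2=2H$ and $k_1k_2=\kappa(p_+)>0$. To leading order, $N_1N_2=k_1k_2xy$ and $dz\wedge d\nu=k_1k_2(k_2-k_1)xy\,dx\wedge dy$. So $\gamma(p_+)=k_2-k_1$.

Suppose that $\gamma(p_+)=0$. Then $k_1=k_2=H$. The quadratic terms of (4.5) give
$$(\partial_x^2+\partial_y^2)w_4=H^2(x^2-y^2)-2H^3(x^2+y^2),$$
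so $c_1-c_3=H^2/6$. Consequently
$$\Gamma+2Hw=-6Hw_4+H^3(x^4-y^4)+O_6=\tfrac12H^3(x^4-y^4)+\Pi+O_6,$$
where $\Pi$ is a quartic with $\Pi(x,y)=\Pi(y,x)$. Now
$$dz\wedge d\nu=-\tfrac12\nu^3\,dw\wedge d(\Gamma+2Hw)=\Big(\tfrac H2(x\partial_y-y\partial_x)(\Gamma+2Hw)+O_6\Big)dx\wedge dy .$$
On the diagonal $x=y$, the term $\Pi$ contributes nothing, and the coefficient equals $-2H^4x^4+O(x^6)$. But $N_1N_2>0$ on the diagonal for small $x\neq0$. This contradicts $\gamma\ge0$. ∎

## 5. An inequality on each slice

For plane vectors write $[U,\tilde U]=U_1\tilde U_2-U_2\tilde U_1$. For a smooth map $U:\Sigma^\circ\to\mathbb R^2$ define
$$\mathfrak a(U)=\oint[U,U_\theta]\,d\theta=2\oint U_1\,dU_2 .$$
This function of $t$ is twice the signed area of the closed curve $U(\cdot,t)$.

Define $W=(W_1,W_2)$ by
$$W_1=\int_{\pi/2}^\theta\alpha_1(\partial_\theta)\,d\theta,\qquad W_2=\int_0^\theta\alpha_2(\partial_\theta)\,d\theta .$$
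The first integrand, $x_\theta+xz_\theta$, is odd about $\theta=0$ and even about $\theta=\pi/2$. The second has the opposite parities. So $W$ is $2\pi$-periodic in $\theta$ and symmetric. Put
$$b(t)=\oint x\,\alpha_2 .$$

**Proposition 5.1.** *For every $t\in(t_-,t_+)$ and every $s\in\mathbb R$,*
$$\mathfrak a(W-sY)+4Hs\,b\ \ge\ \mathfrak a(X)-\frac{\pi^2}{64}\oint\Lambda\,d\theta .$$

*Proof.* Fix $t$. In this proof, unmarked integrals are over $0\le\theta\le\pi/2$. Put $\sigma=-z$. By Proposition 4.1, $d\sigma=\sigma_\theta\,d\theta$ is a nonnegative measure on this interval.

**Step 1: a family of quadratic forms.** Consider smooth pairs $U=(U_1,U_2)$ on $[0,\pi/2]$ with $U_1(\pi/2)=0$ and $U_2(0)=0$. On this space define a symmetric bilinear form and an operator by
$$(U\mid\tilde U)=\frac12\int(U_1\,d\tilde U_2+\tilde U_1\,dU_2),\qquad
TU=\Big(\int_\theta^{\pi/2}U_1\,d\sigma,\ \int_0^\theta U_2\,d\sigma\Big).$$
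Integration by parts gives
$$(TU\mid\tilde U)=\frac12\int(U_1\tilde U_2+\tilde U_1U_2)\,d\sigma, \tag{5.1}$$
so $T$ is self-adjoint for this form. Put $m_k(U)=(T^kU\mid U)$ for integers $k\ge0$. For a symmetric map, $\mathfrak a(U)=8m_0(U)$. We need three properties.

* **(a)** $m_k((1+T)U)=m_k(U)+2m_{k+1}(U)+m_{k+2}(U)$.
* **(b)** If $0\le U\le\tilde U$ componentwise, then $0\le m_k(U)\le m_k(\tilde U)$ for $k\ge1$.
* **(c)** If $U_1$ is nonincreasing and $U_2$ is nondecreasing, then $m_1(U)^2\le2m_0(U)m_2(U)$.

Property (a) follows from self-adjointness, and (b) follows from (5.1). For (c), Fubini's theorem gives
$$m_k(U)=\iint_{\theta<\theta'}\frac{(\sigma(\theta')-\sigma(\theta))^k}{k!}\,dU_2(\theta)\,\big(-dU_1(\theta')\big),\qquad k=0,1,2.$$
The measure is nonnegative, so the Cauchy–Schwarz inequality applies.

**Step 2: reduction.** Put
$$P=2HX-Y,\qquad n=(e^{-z}N_1,\ e^zN_2).$$
By (3.4), along the slice we have $dP_1=e^{-z}dN_1$ and $dP_2=e^zdN_2$. Comparing derivatives and endpoint values, we get
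$$W=(1+T)X,\qquad P=(1+T)n. \tag{5.2}$$

On our interval $n\ge0$, so $P\ge0$. By (3.7), $Y_1$ is strictly decreasing and $Y_2$ is strictly increasing. Hence $Y\ge0$ and $m_0(Y)>0$. Since $Y+P=2HX$, property (b) gives
$$0\le m_k(Y)\le4H^2m_k(X),\qquad 0\le m_k(P)\le4H^2m_k(X)\qquad(k\ge1). \tag{5.3}$$

Integrating (3.5) over the level circle gives $(X\mid Y)=H(X\mid X)$. Equivalently, $(Y+P\mid Y-P)=0$. Thus the curves $Y$ and $P$ have the same signed area:
$$m_0(Y)=m_0(P)=:m>0. \tag{5.4}$$

Also $b=4(m_0(X)+m_1(X))=4(W\mid X)$. Therefore
$$q(s):=\tfrac18\big(\mathfrak a(W-sY)+4Hsb\big)=m_0(W)-s\,(W\mid Y-P)+s^2m .$$
By (5.2) and (5.4),
$$2H(W\mid Y-P)=\big((1+T)(Y+P)\mid Y-P\big)=m_1(Y)-m_1(P)=:\delta .$$
Minimizing over $s$ and using (a), we obtain
$$q(s)\ge m_0(X)+2m_1(X)+m_2(X)-\frac{\delta^2}{16H^2m}.$$
Since $\oint\Lambda\,d\theta=4\int\Lambda\,d\theta$, it suffices to prove
$$\frac{\delta^2}{4m}\le4H^2\big(2m_1(X)+m_2(X)\big)+\frac{\pi^2H^2}{32}\int\Lambda\,d\theta. \tag{5.5}$$

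Both $m_1(Y)$ and $m_1(P)$ are nonnegative, so $|\delta|$ is at most the larger of them. By (c), $m_1(Y)^2/(4m)\le m_2(Y)/2$. By (5.3), this is at most the right side of (5.5). It remains to bound $m_1(P)^2/(4m)$.

**Step 3: the bound for $P$.** Put $a_k=m_k(n)$ and
$$a_*=\frac12\int\rho^2\,d\theta>0 .$$
For $k\ge1$ we have $a_k\ge0$, and $a_1=\int N_1N_2\,d\sigma$.

Write $(N_1,N_2)=\sqrt{1-\nu^2}\,(\cos\varphi,\sin\varphi)$. The angle $\varphi$ takes values in $[0,\pi/2]$, with endpoint values $0$ and $\pi/2$. We do not assume it is monotone. Expanding $\rho^2d\theta=f_1df_2-f_2df_1$ and $n_1dn_2-n_2dn_1$ gives
$$a_*=\frac12\int(1-\nu^2)\,d\varphi+a_1,\qquad a_0=\frac12\int(1-\nu^2)\,d\varphi-a_1. \tag{5.6}$$
So $a_0+2a_1=a_*$. By (a), (5.2) and (5.4),
$$m=a_*+a_2,\qquad m_1(P)=a_1+2a_2+a_3,\qquad m_2(P)=a_2+2a_3+a_4 .$$

Property (c) applied to $Tn$ gives $a_3^2\le2a_2a_4$. By Cauchy–Schwarz,
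$$\frac{m_1(P)^2}{m}\le\frac{a_1^2}{a_*}+\frac{(2a_2+a_3)^2}{a_2}\le\frac{a_1^2}{a_*}+4m_2(P). \tag{5.7}$$
If $a_2=0$, then $a_3=0$ and the fraction with denominator $a_2$ is omitted. Writing $c_+=\max(c,0)$, we also have
$$\frac{a_1^2}{a_*}\le2a_1+\frac{(a_1-a_*)_+^2}{a_*}. \tag{5.8}$$

To bound the last term, integrate by parts in (5.6), using $\varphi-\pi/4$ as a primitive of $d\varphi$. The boundary terms contribute a nonpositive amount to $a_1-a_*$. Along the slice, $d\nu=-2H\,d\sigma$. Hence
$$a_1-a_*\le\frac12\int\Big(\varphi-\frac\pi4\Big)d(1-\nu^2)\le\frac{\pi H}{2}\int|\nu|\,d\sigma\le\frac{\pi H}4\int\frac{d\sigma}{\sqrt{1-\nu^2}},$$
where we used $2|\nu|\sqrt{1-\nu^2}\le1$. By (4.3), $\sigma_\theta/\sqrt{1-\nu^2}\le\rho\sqrt\Lambda$. Another application of Cauchy–Schwarz gives
$$(a_1-a_*)_+^2\le\frac{\pi^2H^2}{8}\,a_*\int\Lambda\,d\theta .$$
Combine this with (5.7), (5.8) and $a_1\le m_1(P)$:
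$$\frac{m_1(P)^2}{4m}\le\frac12m_1(P)+m_2(P)+\frac{\pi^2H^2}{32}\int\Lambda\,d\theta .$$
By (5.3), this is at most the right side of (5.5). ∎

## 6. Proof of Theorem B

Let $u$ be $-H$ times the outward normal velocity of the family $H\mapsto S_H$. A normal variation with speed $v$ changes $2H$ at the rate $-Lv$. Hence
$$Lu=2H,\qquad 2H\int_\Sigma u\,dA=-2H^2V'(H)=-HA'(H). \tag{6.1}$$
We write $A=A(H)$ and $V=V(H)$.

**Step 1: a first-order system for $u$.** Suppose that $\sum c_lf_l$ and its gradient vanish at a point. By (3.1) and $\det B\ne0$, the field $\sum c_lF_l$ vanishes there, so all $c_l$ are zero. Hence there are unique smooth functions $Z_1,Z_2,Z_3$ on $\Sigma$ such that
$$u=\sum_lZ_lf_l,\qquad \nabla u=\sum_lZ_l\nabla f_l .$$
Differentiating these relations gives
$$\sum_lf_l\nabla Z_l=0,\qquad \sum_l\langle\nabla Z_l,\nabla f_l\rangle=Lu=2H .$$
Using (3.2), we obtain
$$\begin{aligned}
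dZ_i\wedge dY_j+dY_i\wedge dZ_j
&=\big(\langle\nabla Z_i,f_k\nabla f_i-f_i\nabla f_k\rangle+\langle\nabla Z_j,f_k\nabla f_j-f_j\nabla f_k\rangle\big)dA\\
&=2Hf_k\,dA .
\end{aligned} \tag{6.2}$$
So the forms $dZ_i$ satisfy the same relations as the forms $\alpha_i$ in (3.3).

Put $Z=(Z_1,Z_2)$. For a function $h$ on $\Sigma^\circ$ define
$$Dh=h_tY_\theta-h_\theta Y_t .$$
The cases $k=1,2$ of (6.2) and (3.3) read
$$Z_\theta+DZ_3=2H\rho\Lambda\,\mathbf e'=W_\theta+Dz. \tag{6.3}$$
The case $k=3$ of (6.2) reads $[Z_\theta,Y_t]-[Z_t,Y_\theta]=2Hf_3\Lambda$. After integration by parts in $\theta$, it gives for every smooth $h$
$$\oint[Z,Dh]\,d\theta=\frac d{dt}\oint h\,[Z,Y_\theta]\,d\theta+2H\oint hf_3\Lambda\,d\theta. \tag{6.4}$$

**Step 2: comparison of $Z$ with $W$.** Define
$$\zeta(t)=\frac{\oint(Z_3-z)\,r\,d\theta}{\oint r\,d\theta},\qquad g=z+\zeta(t)-Z_3,\qquad U=W-\zeta'(t)Y-Z .$$
The function $\zeta$ is smooth and bounded on $(t_-,t_+)$. Since $Z_3-z$ is continuous at the poles, $g\to0$ uniformly as $t\to t_\pm$. By the definition of $\zeta$ and by (6.3),
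$$\oint gr\,d\theta=0,\qquad U_\theta=-Dg. \tag{6.5}$$

Call a function of $t$ *negligible* if it is the derivative of a smooth function that tends to $0$ at both $t_-$ and $t_+$. We claim that
$$\mathfrak a(U)\le\text{a negligible function}. \tag{6.6}$$

Put $\hat U=U-gY_t$. By (6.5) and (3.7),
$$\hat U_\theta=-(gY_\theta)_t=-(gr)_t\,\mathbf e' .$$
So $\eta=\mathbf e\cdot\hat U$ satisfies $\eta_{\theta\theta}+\eta=-(gr)_t$. By (6.5), $\oint\eta\,d\theta=0$. Wirtinger's inequality gives
$$\mathfrak a(\hat U)=\oint\eta\,(\eta+\eta_{\theta\theta})\,d\theta=\oint(\eta^2-\eta_\theta^2)\,d\theta\le0 .$$
Next,
$$\begin{aligned}
\mathfrak a(U)-\mathfrak a(\hat U)
&=\oint\Big(-2\big[gY_t,(gY_\theta)_t\big]+g^2[Y_t,Y_{t\theta}]\Big)d\theta\\
&=\oint g^2[Y_{tt},Y_\theta]\,d\theta-\frac d{dt}\oint g^2[Y_t,Y_\theta]\,d\theta .
\end{aligned}$$
By (3.7), $[Y_{tt},Y_\theta]=-r^2/\rho^4\le0$. Also $[Y_t,Y_\theta]=-\kappa f_3\Lambda$ is bounded. Since $g\to0$ at the poles, the last term is negligible. This proves (6.6).

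**Step 3: a lower bound on each slice.** Write $\equiv$ for equality up to a negligible function. At the poles, $|Y_\theta|=\kappa\rho\Lambda\to0$. So for bounded $h$, the derivative term in (6.4) is negligible. From (6.3), (6.4) and (6.5) we get
$$\mathfrak a(Z)\equiv2H\oint(u-2Z_3f_3)\Lambda\,d\theta,\qquad \oint[Z,U_\theta]\,d\theta\equiv-2H\oint gf_3\Lambda\,d\theta .$$
Expanding $\mathfrak a(Z+U)$ and using $Z_3+g=z+\zeta$ gives
$$\mathfrak a(W-\zeta'Y)\equiv2H\oint u\Lambda\,d\theta-4H\oint(z+\zeta)f_3\Lambda\,d\theta+\mathfrak a(U).$$

We have $d(x\alpha_2)=\alpha_1\wedge\alpha_2=f_3\,dA$. By (3.8), $b'=-\oint f_3\Lambda\,d\theta$ and $b\to0$ at $t_\pm$. Since $\zeta$ is bounded, $\oint\zeta f_3\Lambda\,d\theta=-\zeta b'\equiv\zeta'b$. Therefore
$$2H\oint u\Lambda\,d\theta\equiv\mathfrak a(W-\zeta'Y)+4H\zeta'b+4H\oint zf_3\Lambda\,d\theta-\mathfrak a(U).$$

Apply (6.6), and apply Proposition 5.1 with $s=\zeta'(t)$. Integrate the resulting inequality over compact subintervals that exhaust $(t_-,t_+)$. We obtain
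$$2H\int_\Sigma u\,dA\ \ge\ \int_{t_-}^{t_+}\mathfrak a(X)\,dt+4H\int_\Sigma zf_3\,dA-\frac{\pi^2}{64}A. \tag{6.7}$$

**Step 4: evaluation.** The fields $zF_3$ and $zE_3$ have divergence $1$. Hence
$$\int_\Sigma zf_3\,dA=\int_\Sigma z\nu\,dA=V .$$
Since $dx\wedge dy=\nu\,dA$, formula (3.8) and integration by parts in $t$ give
$$\int_{t_-}^{t_+}\mathfrak a(X)\,dt=2\int_\Sigma t\nu\,dA=4HV-2\int_\Sigma\nu^2\,dA .$$

The map $(x,y,z)\mapsto(\lambda x,\lambda y,z)$ multiplies volume by $\lambda^2$. It multiplies the area element of $\Sigma$ by $\sqrt{\lambda^2(1-\nu^2)+\lambda^4\nu^2}$. The first variation formula at $\lambda=1$ therefore gives
$$\int_\Sigma(1+\nu^2)\,dA=4HV .$$
So the first two terms on the right of (6.7) add up to $8HV-2\int_\Sigma\nu^2\,dA=2A$. Together with (6.1), this proves Theorem B. ∎

## 7. Proof of Theorem A

**Parts (1) and (2).** By (K1) and Theorem B, $V$ is real analytic and $V'<0$. Let $v>0$. By (K4), an isoperimetric region of volume $v$ exists. By (K4) and (K1), every such region is a left translate of some $\Omega_H$, necessarily with $V(H)=v$. Thus $V$ maps onto $(0,\infty)$, which proves (1).

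Since $V$ is injective, $H$ is determined by $v$. Hence the isoperimetric regions of volume $V(H)$ are exactly the left translates of $\Omega_H$. This is (2).

**Part (3).** The function $u$ of §6 satisfies $Q(u,u)=-2H\int u\,dA<0$. It also satisfies $Q(u,v)=0$ for every function $v$ of mean zero. Since the index is one, $Q(v,v)\ge0$ for every such $v$.

Suppose that $v$ has mean zero and $Q(v,v)=0$. By Cauchy–Schwarz for the semidefinite form, $v$ is $Q$-orthogonal to all functions of mean zero. It is also $Q$-orthogonal to $u$, whose mean is not zero. Hence $Lv=0$, and $v\in\operatorname{span}(f_1,f_2,f_3)$ by (K2).

**Part (4).** By (1) and (2), $I=A\circ V^{-1}$ is real analytic. From $A'=2HV'$ we get
$$I'(V(H))=2H,\qquad I''(V(H))=\frac{2}{V'(H)}<0 .\qquad ∎$$

## References

[DM] B. Daniel, P. Mira, *Existence and uniqueness of constant mean curvature spheres in* $\mathrm{Sol}_3$, J. Reine Angew. Math. 685 (2013), 1–32; arXiv:0812.3059.

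[EM] J. M. Espinar, P. Mira, *The isoperimetric problem in the Riemannian Heisenberg 3-space*, arXiv:2611.08309.

[HH] W.-T. Hsiang, W.-Y. Hsiang, *On the uniqueness of isoperimetric solutions and imbedded soap bubbles in non-compact symmetric spaces, I*, Invent. Math. 98 (1989), 39–58.

[Kn] H. Knothe, *Contributions to the theory of convex bodies*, Michigan Math. J. 4 (1957), 39–52.

[Ko] M. Koiso, *Deformation and stability of surfaces with constant mean curvature*, Tohoku Math. J. 54 (2002), 145–159.

[Me] W. H. Meeks III, *Constant mean curvature spheres in* $\mathrm{Sol}_3$, Amer. J. Math. 135 (2013), 763–775.

[MMPR1] W. H. Meeks III, P. Mira, J. Pérez, A. Ros, *Isoperimetric domains of large volume in homogeneous three-manifolds*, Adv. Math. 264 (2014), 546–592; arXiv:1303.4222.

[MMPR2] W. H. Meeks III, P. Mira, J. Pérez, A. Ros, *Constant mean curvature spheres in homogeneous three-manifolds*, Invent. Math. 224 (2021), 147–244; arXiv:1706.09394.

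[MPT] W. H. Meeks III, J. Pérez, G. Tinaglia, *Constant mean curvature surfaces*, arXiv:1605.02512.

[Pe] R. Pedrosa, *The isoperimetric problem in spherical cylinders*, Ann. Global Anal. Geom. 26 (2004), 333–354.

[Pi] C. Pittet, *The isoperimetry of homogeneous Riemannian manifolds*, J. Differential Geom. 54 (2000), 255–302.

[So] R. Souam, *On stable constant mean curvature surfaces in* $\mathbb S^2\times\mathbb R$ *and* $\mathbb H^2\times\mathbb R$, Trans. Amer. Math. Soc. 362 (2010), 2845–2857.

[TU] F. Torralbo, F. Urbano, *Compact stable constant mean curvature surfaces in homogeneous 3-manifolds*, Indiana Univ. Math. J. 61 (2012), 1129–1156.
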